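\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=0.97in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Can}{\mathbf N}
\newcommand{\am}{\mathsf a}
\newcommand{\En}{\mathcal E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Lip}{Lip}

\title{A superprocess limit for critical long-range oriented percolation: replacing the lace expansion by restart estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
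Consider critical oriented percolation on $\Z^d\times\{0,1,\dots\}$ with bond probabilities decaying like $|x|^{-d-\alpha}$, where $0<\alpha<2$ and $d>2\alpha$. For sufficiently spread-out models, van der Hofstad and Sakai conjectured that the $r$-point functions converge to the moment measures of the superprocess with $\alpha$-stable motion. Only the case $r=2$ was known. We prove the conjecture for all $r$, and without the spread-out assumption. We also obtain the asymptotics of the survival probability and weak convergence of the cluster on path space. The proof uses no lace expansion. It rests on short-time estimates for the process restarted from its current state. At deterministic times these identify the limit, and at stopping times they give tightness. As an application, we construct the incipient infinite cluster and find its scaling limit.

\medskip
\noindent\textbf{Keywords:} oriented percolation; long-range models; superprocesses; tightness; stopping times; incipient infinite cluster

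\smallskip
\noindent\textbf{MSC2020:} Primary 60K35; Secondary 60F17, 60J68, 82B43
\end{abstract}

\section{Introduction}

Above the upper critical dimension, critical percolation clusters are expected to resemble critical branching random walks, and hence to scale to superprocesses. For short-range oriented percolation this dimension is $4$. For sufficiently spread-out models with $d>4$, Nguyen and Yang \cite{NY} proved a Gaussian limit for the two-point function, and van der Hofstad and Slade \cite{HSl} showed that all $r$-point functions converge to the moment measures of super-Brownian motion. Convergence of the $r$-point functions is in turn the main input for convergence of finite-dimensional distributions \cite{HP} and for the survival asymptotics in \cite{HH}. Background on percolation and on superprocesses can be found in \cite{Gr} and \cite{Pe}.

If the bond probabilities decay like $|x|^{-d-\alpha}$ with $\alpha<2$, the upper critical dimension drops to $2\alpha$, and much less is known. Chen and Sakai \cite{CS1,CS2} proved that the two-point function has an $\alpha$-stable limit when $d>2\alpha$ and a spread-out parameter is large. Van der Hofstad and Sakai \cite[Sect.~1]{HSa} conjectured that, in this setting, all $r$-point functions converge to the moment measures of the superprocess with $\alpha$-stable motion and finite-variance branching. Van der Hofstad and Holmes \cite{HH} single out the same statement as the step needed to extend their limit theorem to long-range models. To our knowledge it has remained open for every $r\ge3$.

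The existing approach to oriented models is global and perturbative. The limit is identified by a lace expansion for the $r$-point functions, which needs a small parameter. Tightness is reduced in \cite{HHP} to moment bounds involving the $r$-point functions for $r\le5$, which were verified there for lattice trees. Other methods have recently appeared for \emph{unoriented} percolation. Hutchcroft \cite{Hu1} obtained superprocess limits for long-range percolation with $d>3\alpha$ without a small parameter, and the $k$-point functions and scaling limit of high-dimensional finite-range percolation are treated in \cite{BH,CCFK,CCHS}. These results do not cover oriented models.

\medskip
\noindent\textbf{Contribution of this paper.}
We prove the conjecture of van der Hofstad and Sakai, together with the survival asymptotics and convergence on path space, for all $\alpha\in(0,2)$ and $d>2\alpha$. No spread-out parameter is needed, so that the two-point asymptotics are also new in this generality.

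In the tightness step we use a criterion of Szymanski and Wunderlich \cite{SW}, who build on Aldous \cite{Al}. They show that $M_1$ tightness amounts to excluding, at stopping times, an excursion that is quickly undone. For Markov processes they reduce this to two tasks: showing that the state at a stopping time lies in a good set, and estimating the process restarted from that set over a short time. In oriented percolation an analogous obstacle is a burst of mass stored in tight clumps, whose descendants then coalesce. We prove a restart estimate which holds for \emph{every} configuration of at most macroscopic size, however clumped. The estimates behind it also give the conditional mean and variance of the mass, and so replace the expansion for the higher-point functions.

Several other ingredients have precedents. The a priori bounds are proved by varying a cut-off on the bond length, a method due to Hutchcroft \cite{Hu0,Hu1}. A second-moment inequality specific to oriented models (Lemma~\ref{lem:second}) lets us use it for all $d>2\alpha$. Harmonic functions for the contact process, analogous to our function $H$, appear in Swart \cite{Sw}. Replacing local observables by multiples of the mass is a standard step in superprocess limits, see Durrett and Perkins \cite{DP}. The passage to the survival probability adapts \cite{HH,KN}.

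\section{Main results}

Fix $\alpha\in(0,2)$ and an integer $d>2\alpha$. Let $q:\Z^d\to[0,1)$ satisfy $q(x)=q(-x)$ and, for some $c,C,v\in(0,\infty)$,
\begin{equation}\label{eq:kernel}
c\le |x|^{d+\alpha}q(x)\le C\ \text{ for large }|x|,
\qquad
\sum_xq(x)(1-\cos k\cdot x)\sim v|k|^\alpha\ \text{ as }k\to0 .
\end{equation}
Both conditions hold if $|x|^{d+\alpha}q(x)$ has a positive finite limit. Each bond $((x,t),(y,t+1))$ is open with probability $q(y-x)$, independently of the others. For finite $A\subset\Z^d$, let $\xi^A_t$ be the set of $y$ such that an open oriented path leads from $A\times\{0\}$ to $(y,t)$. We write $\xi^x_t:=\xi_t^{\{x\}}$, $\xi_t:=\xi^0_t$ and
\[
\tau_t(x):=\Pro(x\in\xi_t),\qquad \chi_t:=\E|\xi_t|,\qquad \theta_t:=\Pro(\xi_t\ne\emptyset).
\]
We assume throughout that $q$ is \emph{critical}: the sum $\sum_t\chi_t$ is infinite, but is finite when $q$ is replaced by $\beta q$ for any $\beta<1$. This includes the kernels $q=p_cD$ for which the stable limit is proved in \cite{CS2}, whatever the spread-out parameter, as long as $p_cD<1$.

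\begin{theorem}[Two-point function]\label{thm:two}
We have $\sup_x\tau_t(x)\le C(1+t)^{-d/\alpha}$, and $\am:=\lim_t\chi_t$ exists in $[1,\infty)$. With $b(t):=(\am vt)^{1/\alpha}$,
\begin{equation}\label{eq:clt}
\lim_{t\to\infty}\ \sum_x\tau_t(x)\,e^{ik\cdot x/b(t)}=\am\,e^{-|k|^\alpha},\qquad k\in\R^d .
\end{equation}
\end{theorem}

We recall the limiting object from \cite[Ch.~II]{Pe}. Let $Y$ have characteristic function $e^{-|k|^\alpha}$, and put $P_t\phi(x):=\E\phi(x+t^{1/\alpha}Y)$. For $\gamma>0$ and bounded continuous $\phi\ge0$, let $V_t\phi\ge0$ solve
\begin{equation}\label{eq:V}
V_t\phi=P_t\phi-\frac\gamma2\int_0^tP_{t-s}\big((V_s\phi)^2\big)\diff s .
\end{equation}
The semigroup $(V_t)$ commutes with translations and is a contraction in the supremum norm, so it preserves Lipschitz functions. Let $\mathcal M$ be the space of finite measures on $\R^d$ with the weak topology. The \emph{canonical measure} $\Can$ with branching rate $\gamma$ is a $\sigma$-finite measure on continuous $\mathcal M$-valued paths started from $0$. It is determined by
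\begin{equation}\label{eq:canonical}
\Can\big[1-e^{-\sum_iX_{t_i}(\phi_i)}\big]=V_{t_1}\psi(0),
\qquad
\psi:=\phi_1+V_{t_2-t_1}\big(\phi_2+\dots+V_{t_l-t_{l-1}}\phi_l\big),
\end{equation}
for $0<t_1<\dots<t_l$, where the expression for $\psi$ is nested. For constant $\beta>0$ one has $V_t\beta=\beta/(1+\gamma\beta t/2)$, so that $\Can(X_t\ne0)=2/(\gamma t)$. The rescaled cluster is
\[
X^n_t:=\frac1n\sum_{x\in\xi_{\lfloor nt\rfloor}}\delta_{x/b(n)},\qquad t\ge0 .
\]

\begin{theorem}[Superprocess limit]\label{thm:main}
There is $\gamma\in(0,\infty)$ such that $n\theta_n\to2\am/\gamma$ and, for every $s>0$,
\[
\Pro\big(X^n\in\cdot\mid X^n_s\ne0\big)\ \longrightarrow\ \Can\big(\,\cdot\mid X_s\ne0\big)
\]
weakly on the Skorokhod space $\mathbf D([0,\infty),\mathcal M)$ with the $J_1$ topology.
\end{theorem}

\begin{cor}[Conjecture of van der Hofstad and Sakai]\label{cor:rpt}
For all $l\ge1$, $t_1,\dots,t_l>0$ and $k_1,\dots,k_l\in\R^d$,
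\[
\lim_{n\to\infty}\ \frac1{n^{l-1}}\sum_{x_1,\dots,x_l}\Pro\big(x_j\in\xi_{\lfloor nt_j\rfloor}\text{ for all }j\big)\prod_{j=1}^le^{ik_j\cdot x_j/b(n)}
=\am\,\Can\Big[\prod_{j=1}^l\int e^{ik_j\cdot x}X_{t_j}(\mathrm dx)\Big].
\]
\end{cor}

In the notation of \cite{HSa}, $r=l+1$, $A=\am$ and $A^2V=\gamma$. Unlike the lace expansion, our method gives no rate of convergence. We do not treat $\alpha\ge2$ or $d=2\alpha$.

\section{Proofs}

\subsection{Outline of the proof of Theorems \ref{thm:two} and \ref{thm:main}}

In this section we derive both theorems from ten lemmas, whose proofs are deferred to Section~\ref{sec:lemmas}.

The plan is as follows. A bond of length about $\ell$ lands on one of about $\ell^d$ sites, so the cluster it starts rarely overlaps the existing one. This gives upper bounds on $\chi_t$ and $\tau_t$. These bounds show that a configuration of $O(n)$ points becomes sparse within time $o(n)$. From a sparse configuration, one more step isolates a positive fraction of the points, and isolated points all have nearly the same future. A Doeblin-type argument then shows that the expected future depends on the local shape of the configuration only through one harmonic function $H$. This is the restart estimate, which we apply first at deterministic times and then at stopping times.

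Constants $c,C$ may change from line to line. The letters $A,B,F$ denote finite subsets of $\Z^d$, $\Lambda_R$ is the lattice ball of radius $R$, and $*$ is convolution on $\Z^d$. For a function $f$ of finite sets, put
\[
Q_tf(A):=\E f(\xi^A_t),\qquad \nabla_xf(A):=f(A\cup\{x\})-f(A),\qquad h_t(A):=\E|\xi^A_t| .
\]
We use the following standard facts. We have $\xi_t^A=\bigcup_{x\in A}\xi^x_t$ and $\chi_{s+t}\le\chi_s\chi_t$. The law of the bonds is invariant under time reversal. Given $\xi_t^A$, the events $\{y\in\xi^A_{t+1}\}$ are independent, and their probabilities sum to at most $\|q\|_1|\xi^A_t|$. We also use Russo's formula and the BK inequality \cite[Ch.~2]{Gr}.

\medskip
\noindent\emph{Step 1: a priori bounds.} A superscript $\ell$ refers to the model with kernel $q\ind_{\Lambda_\ell}$.

\begin{lem}\label{lem:second}
For every symmetric kernel bounded by $q$, we have $\E|\xi_t|^2\le\chi_t\sum_{s\le t}\chi_s$.
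\end{lem}

\begin{lem}\label{lem:apriori}
We have $1\le\chi_t\le\bar\chi:=\sup_s\chi_s<\infty$ and $\|\tau_t\|_\infty\le C(1+t)^{-d/\alpha}$. For all large $\ell$,
\[
\chi^\ell_t\le Ce^{-ct/\ell^\alpha},\qquad \sum_{t,x}|x|^2\tau^\ell_t(x)\le C\ell^{2+\alpha}.
\]
\end{lem}

\noindent\emph{Step 2: loss of memory.} Put $G:=\sum_{t\ge0}\tau_t*\tau_t$. By Lemma~\ref{lem:apriori}, $\|\tau_t*G\|_\infty\le C(1+t)^{1-d/\alpha}$. Since $d>2\alpha$, it follows that $\|G\|_2^2=\sum_t(\tau_t*\tau_t*G)(0)<\infty$. A \emph{potential} is a function $K=G*\nu$, where $\nu\ge0$ is symmetric and summable. Given a potential, define
\[
\En_R(A):=\sum_{x,y\in A,\ |x-y|>R}K(x-y),\qquad \varepsilon_K(R):=\bar\chi\sum_{|z|>R}G(z)K(z).
\]
As $G$ and $K$ are square summable, $\varepsilon_K(R)\to0$ when $R\to\infty$.

\begin{lem}\label{lem:collision}
For all $x,y,z,t,A,R$ and every potential $K$,
\begin{gather}
\sum_{w}\Pro(w\in\xi^x_t,\ w+z\in\xi^y_t)\le\ind_{\{z\ne0\}}G(x-y+z)+\bar\chi G(x-y),\label{eq:collision}\\
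\sum_w\Pro(w,w+z\in\xi_t)\le\bar\chi G(z),\label{eq:pair}\\
\E\,\En_R(\xi^A_t)\le\varepsilon_K(R)|A|+C_K|A|(|A|-1)(1+t)^{1-d/\alpha}.\label{eq:energy}
\end{gather}
\end{lem}

Call $f$ \emph{$K$-regular} if $f(\emptyset)=0$ and $|\nabla_x\nabla_yf|\le K(x-y)$ for all $x,y$. The case $x=y$ gives $|\nabla_xf|\le K(0)$, and telescoping gives
\begin{equation}\label{eq:regular}
|f(A\cup B\cup B')-f(A\cup B)-f(A\cup B')+f(A)|\le\sum_{x\in B,\,y\in B'}K(x-y).
\end{equation}
Since $|\nabla_x\nabla_yh_t|\le\E|\xi^x_t\cap\xi^y_t|$, each $h_t$ is $\bar\chi G$-regular. Choose a subsequence along which $T^{-1}\sum_{t<T}h_t(A)$ converges for every $A$. Let $H$ be the limit, divided by its value at $\{0\}$, which lies in $[1,\bar\chi]$. Then $H$ is translation invariant and $\bar\chi G$-regular, and
\[
H(\{0\})=1,\qquad 0\le\nabla_xH\le1,\qquad Q_tH=H,
\]
the last identity by dominated convergence. In particular $H=Q_tH\le h_t$. For a potential $K$ and $\eta>0$, define the set of isolated points
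\[
\Iso_{K,\eta}(B):=\Big\{x\in B:\sum_{y\in B\setminus\{x\}}K(x-y)\le\eta\Big\}.
\]

\begin{lem}[Maximum principle]\label{lem:max}
Let $K$ be a potential.
\begin{enumerate}[(a)]
\item For each $\eta>0$ there is $c>0$ with $\liminf_t\E|\Iso_{K,\eta}(\xi^A_t)|\ge cH(A)$ for all $A$.
\item Suppose that $|u(A)|\le C|A|$, that $u\le Q_1u$, and that $\nabla_xu(A)\le\sum_{y\in A}K(x-y)$ whenever $x\notin A$. Then $u\le0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:clt}
The limit $\am=\lim_t\chi_t$ exists, and \eqref{eq:clt} holds.
\end{lem}

Lemmas~\ref{lem:apriori} and~\ref{lem:clt} prove Theorem~\ref{thm:two}.

\medskip
\noindent\emph{Step 3: restarting at deterministic times.} Fluctuations are controlled by the next lemma.

\begin{lem}\label{lem:mart}
Suppose that $|\nabla_xf|\le1$ for all $x$, and let $M_r:=Q_{N-r}f(\xi^A_r)$ for $0\le r\le N$. For $s<t\le N$, $|\lambda|\le1$ and $p\ge2$, this martingale satisfies
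\[
\E\exp\Big(\lambda(M_t-M_s)-C\lambda^2\sum_{r=s}^{t-1}|\xi^A_r|\Big)\le1,
\qquad
\E|M_t-M_s|^p\le C_p(t-s)^{p/2}\max_{r<t}\E|\xi^A_r|^{p/2}.
\]
Moreover, $\E|\xi_t|^p\le C_p(1+t)^{p-1}$ for all $p\ge1$.
\end{lem}

An \emph{observable} is a bounded function $w$ of finite sets with $w(\emptyset)=0$. It is \emph{local} if $w(A)=w(A\cap\Lambda_R)$ for some fixed $R$. It is \emph{quasi-local} if it vanishes unless $0\in A$ and, for some potential $K$,
\[
|w(A)-w(A')|\le\sum_{y\in A\setminus A'}K(y)\qquad\text{whenever }0\in A'\subset A .
\]
In either case, for bounded $g:\R^d\to\R$ we put
\[
w[g](A):=\sum_{x\in\Z^d}g(x)w(A-x),\qquad \bar g(A):=\sum_{x\in A}g(x).
\]
Thus $\bar g=w_0[g]$, where $w_0(A):=\ind_{\{0\in A\}}$. Order $\Z^d$ lexicographically and let $A_{<x}:=\{y\in A:y<x\}$. Revealing the independent sets $\xi^x_1$ in this order gives
\begin{gather*}
\Gamma f(A):=\Var f(\xi^A_1)=\sum_{x\in A}\Gamma_xf(A),\\
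\Gamma_xf(A):=\E\Big(\E[f(\xi_1^A)\mid\xi^y_1,\,y\le x]-\E[f(\xi_1^A)\mid\xi^y_1,\,y<x]\Big)^2 .
\end{gather*}
The contributions of the origin to $H$ and to $\Gamma H$ are
\[
w_1(A):=\ind_{\{0\in A\}}\nabla_0H(A_{<0}),\qquad w_2(A):=\ind_{\{0\in A\}}\Gamma_0H(A).
\]
Note that $w_1\ge0$ and $w_1[1]=H$. Finally, let
\[
\mathcal L_t:=\{g:\|g\|_\infty\le1,\ \Lip(g)\le1/b(t)\},\qquad \Pi_tg(x):=\E g(x+b(t)Y).
\]
For $\phi_n:=\phi(\cdot/b(n))$ we have $X^n_t(\phi)=n^{-1}\bar\phi_n(\xi_{\lfloor nt\rfloor})$ and $\Pi_t\phi_n=(P_{t/n}\phi)_n$.

\begin{lem}[Restart estimate]\label{lem:restart}
The observables $w_1,w_2$ are quasi-local. For each local $w$, the limit $\langle w\rangle:=\lim_t\E w[1](\xi_t)$ exists. Moreover, there are a potential $K$ and numbers $\varepsilon_{R,t}$, tending to $0$ as $t\to\infty$ for fixed $R$, such that for all $A,R$, all $t\ge1$ and all $g\in\mathcal L_t$,
\begin{align}
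\big|Q_tw[g](A)-\langle w\rangle\,w_1[\Pi_tg](A)\big|&\le\varepsilon_{R,t}|A|+\En_R(A),\label{eq:restart1}\\
\big|\Gamma(Q_t\bar g)(A)-\am^2w_2[(\Pi_tg)^2](A)\big|&\le\varepsilon_{R,t}|A|+\En_R(A).\label{eq:restart2}
\end{align}
\end{lem}

\begin{lem}\label{lem:lln}
For quasi-local $w$, the limit $\langle w\rangle:=\lim_t\E w[1](\xi_t)$ also exists. If $t_n\to\infty$, $\sup_n\|g_n\|_\infty<\infty$ and $\Lip(g_n)\to0$, then
\[
\E\big|w[g_n](\xi_{t_n})-\am^{-1}\langle w\rangle\,\bar g_n(\xi_{t_n})\big|\longrightarrow0 .
\]
Furthermore, $\langle w_1\rangle=1$ and $\langle w_2\rangle>0$.
\end{lem}

We define $\gamma:=\am\langle w_2\rangle$, and write $\E_s$ for conditional expectation given $(\xi_r)_{r\le\lfloor ns\rfloor}$.

\begin{lem}\label{lem:laplace}
For $0<s<t$ and bounded Lipschitz $\phi\ge0$,
\[
\lim_{n\to\infty}n\,\E\big|\E_se^{-X^n_t(\phi)}-e^{-X^n_s(V_{t-s}\phi)}\big|=0 .
\]
\end{lem}

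We can now identify the limit. In \eqref{eq:canonical}, let the $\phi_i\ge0$ be bounded and Lipschitz, and let $0<s<t_1$. Applying Lemma~\ref{lem:laplace} repeatedly, and then \eqref{eq:clt} and the bound $n\E X^n_s(1)^2\le Cs+o(1)$, we get
\[
\frac n\am\E\big[1-e^{-\sum_iX^n_{t_i}(\phi_i)}\big]
=\frac n\am\E\big[1-e^{-X^n_s(V_{t_1-s}\psi)}\big]+o(1)
=P_sV_{t_1-s}\psi(0)+O(s)+o(1).
\]
By \eqref{eq:V}, $P_sV_{t_1-s}\psi=V_{t_1}\psi+O(s)$. Letting $s\downarrow0$ gives
\begin{equation}\label{eq:fdd}
\frac n\am\,\E\big[1-e^{-\sum_iX^n_{t_i}(\phi_i)}\big]\longrightarrow\Can\big[1-e^{-\sum_iX_{t_i}(\phi_i)}\big].
\end{equation}

We turn to survival. By \eqref{eq:fdd},
\begin{equation}\label{eq:mass}
\lim_nn\,\E\big[1-e^{-\beta|\xi_n|/n}\big]=\frac{\am\beta}{1+\gamma\beta/2},
\end{equation}
which increases to $2\am/\gamma$ as $\beta\to\infty$. Hence $\liminf n\theta_n\ge2\am/\gamma$. For the upper bound we use $\theta_{n+m}\le\E[1\wedge\theta_m|\xi_n|]$. Take $\beta=24\am/\gamma$. If $n$ is large and $n\theta_n\ge\beta$, then
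\[
\theta_{2n}\le\frac{n\theta_n}\beta\,\E\Big[1\wedge\frac{\beta|\xi_n|}n\Big]\le\frac{2\theta_n}\beta\,n\E\big[1-e^{-\beta|\xi_n|/n}\big]\le\frac{\theta_n}4 .
\]
So $2n\theta_{2n}\le\max(n\theta_n/2,2\beta)$ for all large $n$, and by monotonicity $\theta_n\le C/n$. Consequently, for $\delta,L>0$,
\[
\theta_{n+\lceil\delta n\rceil}\le\E\Big[1\wedge\frac{C|\xi_n|}{\delta n}\Big]\le\frac{\E\big[1-e^{-LC|\xi_n|/(\delta n)}\big]}{1-e^{-L}} .
\]
Using \eqref{eq:mass}, and letting $L\to\infty$ and $\delta\downarrow0$, we conclude that $n\theta_n\to2\am/\gamma$.

It follows that $\lim_nn\E[\ind_{\{X^n_s\ne0\}}-(1-e^{-\beta X^n_s(1)})]$ tends to $0$ as $\beta\to\infty$, and the integrand is nonnegative. The expression $\frac n\am\E[(1-e^{-\beta X_s^n(1)})e^{-\sum_iX^n_{t_i}(\phi_i)}]$ is a difference of two terms covered by \eqref{eq:fdd}. Hence the joint Laplace functionals under $\Pro(\cdot\mid X^n_s\ne0)$ converge to those under $\Can(\cdot\mid X_s\neq0)$. This proves convergence of the finite-dimensional distributions in Theorem~\ref{thm:main}.

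\medskip
\noindent\emph{Step 4: restarting at stopping times.} We phrase this step in the format of \cite[Thm.~4.1]{SW}. Fix a bounded Lipschitz $\phi$ and numbers $L>1$ and $T,\eta,\delta>0$. A state is good if restarting from it causes no rapid drift of the mass:
\[
\mathcal G_n:=\big\{A:\ |Q_m\bar\phi_n(A)-\bar\phi_n(A)|\le\eta n\text{ for all }0\le m\le2\delta n\big\}.
\]
Let $\rho:=\inf\{t:|\xi_t|>Ln\}$.

\begin{lem}\label{lem:good}
If $4\am L\sup_{r\le3\delta}\|P_r\phi-\phi\|_\infty<\eta$, then $n\Pro(\xi_t\notin\mathcal G_n\text{ for some }t\le\rho\wedge Tn)\to0$.
\end{lem}

First take $\phi=1$, $\eta=1$ and $\delta=T$, and put $N:=\lfloor Tn\rfloor$. If $\rho\le N$ and $\xi_\rho\in\mathcal G_n$, then the nonnegative martingale $h_{N-t}(\xi_t)$ exceeds $(L-1)n$ at time $\rho$. By Doob's inequality, for every $T$,
\begin{equation}\label{eq:contain}
\limsup_nn\,\Pro(\rho\le Tn)\le\bar\chi/(L-1).
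\end{equation}

Now let $\phi$ be general and $\varepsilon>0$. Take $\eta=\varepsilon/4$, and let $\delta\le1$ be small enough for Lemma~\ref{lem:good}. For an integer-valued stopping time $\sigma\le Tn$, put $m:=\lfloor2\delta n\rfloor$ and
\[
O_\sigma:=n^{-1}\max_{r\le m}|\bar\phi_n(\xi_{\sigma+r})-\bar\phi_n(\xi_\sigma)| .
\]
By the strong Markov property and Lemma~\ref{lem:mart}, $r\mapsto Q_{m-r}\bar\phi_n(\xi_{\sigma+r})$ is a martingale whose total variance, given the past at $\sigma$, is at most $C\delta n|\xi_\sigma|$. Whenever $\xi_{\sigma+r}$ is good, it lies within $\varepsilon n/4$ of $\bar\phi_n(\xi_{\sigma+r})$. Doob's inequality, together with Lemma~\ref{lem:good} and \eqref{eq:contain} for the horizon $T+2$, gives, uniformly in $\sigma$,
\begin{equation}\label{eq:stop1}
n\,\Pro(O_\sigma>\varepsilon)\le\frac{\bar\chi}{L-1}+\frac{C\delta}{\varepsilon^2}\,\E\big[|\xi_\sigma|;\,\sigma<\rho\big]+o(1).
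\end{equation}
The expectation equals $1$ if $\sigma=0$. If $\sigma\ge s_0n$ for some $s_0\in(0,T\wedge1)$, it is at most $Ln\theta_{\lceil s_0n\rceil}\le CL/s_0$. For general $\sigma$ and $\delta\le s_0/2$,
\[
O_\sigma\le\max\Big(O_{\sigma\vee\lceil s_0n\rceil},\ 2\|\phi\|_\infty n^{-1}\max_{t\le2s_0n}|\xi_t|\Big).
\]
The second entry is controlled by \eqref{eq:stop1} with $\sigma=0$, $\phi=1$ and $s_0$ in place of $\delta$. Letting $n\to\infty$, $\delta\downarrow0$, $s_0\downarrow0$ and $L\to\infty$, in this order, we obtain
\begin{equation}\label{eq:stop2}
\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \sup_\sigma\ n\,\Pro(O_\sigma>\varepsilon)=0 .
\end{equation}

We now use \cite[Thm.~2.2]{SW}. It concerns real adapted c\`adl\`ag processes $U^n$ on $[0,T]$, continuous at $T$, under the usual conditions. They are $M_1$ tight if and only if their suprema are tight and the variables
\[
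\sup_{t\le\delta}\big(|U^n_t-U^n_0|\vee|U^n_T-U^n_{T-t}|\big),
\qquad
\sup_{(S-\delta)\vee0\le r\le S}\operatorname{dist}\big(U^n_S,[U^n_r,U^n_{S'}]\big)
\]
tend to $0$ in probability as $n\to\infty$ and then $\delta\downarrow0$, uniformly over stopping times $S\le S'\le(S+\delta)\wedge T$. Take $T$ irrational and $U^n=X^n(\phi)$, under the law $\Pro(\cdot\mid X^n_s\ne0)\le Cn\Pro$. Up to a null set, $\lfloor nS\rfloor$ is a stopping time of $\xi$, and the second variable is at most $O_{\lfloor nS\rfloor}$ for large $n$. The first is handled by deterministic $\sigma$. So \eqref{eq:contain} and \eqref{eq:stop2} give $M_1$ tightness. (The bound \eqref{eq:stop2} is two-sided, so Aldous' criterion \cite{Al} would also serve at this point.)

With Step 3 and \cite[Thm.~11.6.6]{Wh}, $X^n(\phi)$ converges in law to $X(\phi)$ in $M_1$. The limit is continuous, so the convergence is locally uniform. Apply this to Lipschitz cut-off functions $\phi^R\downarrow0$ that equal $1$ outside the ball of radius $R$. By Dini's theorem $\sup_{t\le T}X_t(\phi^R)\to0$ as $R\to\infty$. Hence, with high probability uniformly in $n$, the mass of $X^n_t$ outside a large ball is small for all $t\le T$. This property and the $C$-tightness of $X^n(\phi)$, for $\phi$ in a separating class containing $1$, imply $C$-tightness of $X^n$ \cite[Thm.~II.4.1]{Pe}. Theorem~\ref{thm:main} follows.

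\subsection{Proofs of the lemmas}\label{sec:lemmas}

For sequences we write $(f\star g)_t:=\sum_{s=0}^{t-1}f_sg_{t-1-s}$. This product is commutative and associative.

\begin{proof}[Proof of Lemma \ref{lem:second}]
For $y\in B$, put $D_y(B):=h_{t-s}(B)-h_{t-s}(B\setminus\{y\})=\E|\xi^y_{t-s}\setminus\xi^{B\setminus\{y\}}_{t-s}|$. Then $0\le D_y(B)\le\chi_{t-s}$. The sets in this formula are disjoint for distinct $y$, so $\sum_{y\in B}D_y(B)\le h_{t-s}(B)$. Apply the Efron--Stein inequality to the conditionally independent indicators of $\{y\in\xi_s\}$. This gives
\[
\E\Var\big(h_{t-s}(\xi_s)\mid\xi_{s-1}\big)\le\E\sum_{y\in\xi_s}D_y(\xi_s)^2\le\chi_{t-s}\,\E h_{t-s}(\xi_s)=\chi_{t-s}\chi_t .
\]
Summing over $1\le s\le t$ yields $\Var|\xi_t|\le\chi_t\sum_{s<t}\chi_s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
\emph{A differential inequality.} Consider any symmetric kernel bounded by $q$, and let $s<t$. Let $E(x,y,z)$ be the event that $x\in\xi_s$, that $(y,s+1)$ is connected to $(z,t)$, and that $\xi_s\times\{s\}$ is connected to $(z,t)$ without using the bond $((x,s),(y,s+1))$. By a union bound and independence,
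\[
\Pro(E(x,y,z))\le\sum_{x'}\Pro(x,x'\in\xi_s)\,\Pro\big((x',s)\to(z,t),\ (y,s+1)\to(z,t)\big).
\]
By translation invariance and time reversal, the last factor sums over $y,z$ to $\E[|\xi_{t-s}||\xi_{t-s-1}|]$. Hence
\begin{equation}\label{eq:loss}
\sum_{x,y,z}\Pro(E(x,y,z))\le\|q\|_1\,\E|\xi_s|^2\,\E|\xi_{t-1-s}|^2 .
\end{equation}

Let $j:=q\ind_{\Lambda_{2\ell}\setminus\Lambda_\ell}$. For large $\ell$ we have $c_1\ell^{-\alpha}\le\|j\|_1\le C\ell^{-\alpha}$ and $\|j\|_\infty\le C\ell^{-d-\alpha}$. Consider the kernels $q\ind_{\Lambda_\ell}+uj$ for $u\in[0,1]$, and suppose that $Z:=\sum_t\chi_t$ is finite at $u=1$. The above bond is pivotal for $\{z\in\xi_t\}$ exactly when $x\in\xi_s$, $(y,s+1)\to(z,t)$, and $E(x,y,z)$ fails. Russo's formula, \eqref{eq:loss} and Lemma~\ref{lem:second} therefore give
\begin{equation}\label{eq:russo}
\partial_u\tau_t\le\sum_{s<t}\tau_s*j*\tau_{t-1-s},
\qquad
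\partial_u\chi_t\ge(\|j\|_1-\kappa)(\chi\star\chi)_t,
\qquad \kappa:=\|q\|_1\|j\|_\infty Z^2 .
\end{equation}
All derivatives are nonnegative, so these inequalities may be summed over $t$ with nonnegative weights. In particular,
\begin{equation}\label{eq:Z}
\|j\|_1-\kappa\le-\partial_u(1/Z)\le\|j\|_1 .
\end{equation}

\emph{The truncated susceptibility.} Write $Z_\ell:=\sum_t\chi^\ell_t$ and $C_1:=4/c_1$. For the moment replace $q$ by $\beta q$, with $\beta\in[1/2,1)$. If $Z_{2\ell}\le C_1(2\ell)^\alpha$, then \eqref{eq:Z} gives
\[
1/Z_\ell\ge\tfrac12c_1\ell^{-\alpha}-C\ell^{\alpha-d}\ge\tfrac14c_1\ell^{-\alpha}
\]
for $\ell\ge\ell_1$, because $d>2\alpha$. Here $\ell_1$ does not depend on $\beta$. So the bound $Z_\ell\le C_1\ell^\alpha$ passes from $2\ell$ down to $\ell$. It holds for very large $\ell$, since the untruncated sum is finite for $\beta q$. Hence it holds for all $\ell\ge\ell_1$. Letting $\beta\uparrow1$, it holds for $q$ as well.

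We return to $q$. We now know that $\kappa\le C\ell^{\alpha-d}$ and $\kappa Z\le C\ell^{2\alpha-d}$. By criticality, $Z_\ell\to\infty$. Put $\mu_\ell:=\sum_{|x|>\ell}q(x)$. Summing \eqref{eq:Z} over the scales $\ell,2\ell,4\ell,\dots$ gives
\begin{equation}\label{eq:muZ}
1\le\mu_\ell Z_\ell\le1+C\ell^{2\alpha-d}.
\end{equation}

\emph{Moments in time and space.} Let $Z':=\sum_t(t+1)\chi_t$ and $Z'':=\sum_{t,x}|x|^2\tau_t(x)$. Submultiplicativity gives $\sum_t(t+1)^2\chi_t\le2Z^3$, so both are finite for truncated kernels. By \eqref{eq:russo} and the symmetry of $\tau_t$ and $j$,
\[
\partial_uZ'\ge2(\|j\|_1-\kappa)ZZ',\qquad \partial_uZ''\le2\|j\|_1ZZ''+C\ell^{2-\alpha}Z^2 .
\]
Combining these with \eqref{eq:Z}, we find
\[
\partial_u\log\frac{Z'}{Z^2}\ge-2\kappa Z,\qquad \partial_u\frac{Z''}{Z^2}\le2\kappa Z\,\frac{Z''}{Z^2}+C\ell^{2-\alpha}.
\]
The bounds on $\kappa Z$ are summable over dyadic scales. Starting from one of the finitely many truncations with $\ell\in[\ell_1,2\ell_1)$, and using $\alpha<2$, we get $Z'_\ell\ge c_0Z_\ell^2$ for some $c_0>0$, and $Z''_\ell\le C\ell^{2-\alpha}Z_\ell^2\le C\ell^{2+\alpha}$.

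\emph{Conclusion.} Let $\lambda:=c_0/(2Z_\ell)$. Since $e^{-y}\le1-y+y^2/2$ for $y\ge0$,
\[
\Phi:=\sum_te^{-\lambda(t+1)}\chi^\ell_t\le Z_\ell-\lambda Z'_\ell+\lambda^2Z_\ell^3\le(1-c_0^2/4)Z_\ell .
\]
By \eqref{eq:muZ}, $\mu_\ell\Phi\le1-c_0^2/8$ for large $\ell$. Splitting a path at its first bond longer than $\ell$ gives $\chi\le\chi^\ell+\mu_\ell\,\chi^\ell\star\chi$. Hence, for every $N$,
\[
\sum_{t\le N}e^{-\lambda(t+1)}\chi_t\le\frac{\Phi}{1-\mu_\ell\Phi}\le C\ell^\alpha .
\]
As $\lambda\le C\ell^{-\alpha}$ by \eqref{eq:muZ}, we obtain $\sum_{s\le t}\chi_s\le C(t+1)$ for all $t$. Averaging the inequality $\sqrt{\chi_t}\le(\chi_s+\chi_{t-s})/2$ over $s\le t$ shows that $\bar\chi<\infty$. Also $\chi_t\ge1$, since otherwise submultiplicativity would make $\sum_t\chi_t$ finite.

There is $t_0\le2Z_\ell$ with $\chi^\ell_{t_0}\le1/2$. Thus $\chi^\ell_t\le\bar\chi2^{-\lfloor t/t_0\rfloor}\le Ce^{-ct/\ell^\alpha}$. The first inequality in \eqref{eq:russo} now gives
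\[
\|\tau^{2\ell}_t-\tau^\ell_t\|_\infty\le C\ell^{-d-\alpha}\,t\,e^{-ct/\ell^\alpha}.
\]
Summing over $\ell=2^i\ell_1$, $i\ge0$, and adding $\chi_t^{\ell_1}$, we get $\|\tau_t\|_\infty\le C(1+t)^{-d/\alpha}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:collision}]
Take open paths from $(x,0)$ to $(w,t)$ and from $(y,0)$ to $(w+z,t)$. They can be vertex-disjoint only if $z\ne0$. By the BK inequality, this case contributes at most $\tau_t*\tau_t(x-y+z)$. Otherwise they have a first common vertex $(a,s)$, which is reached disjointly from $x$ and $y$ and is connected to $(w,t)$. This case contributes at most $\sum_{s\le t}\sum_a\tau_s(a-x)\tau_s(a-y)\chi_{t-s}$. This proves \eqref{eq:collision}.

By time reversal and translation, the left side of \eqref{eq:pair} equals $\E|\xi^0_t\cap\xi^z_t|$, so \eqref{eq:pair} follows from \eqref{eq:collision}.

For \eqref{eq:energy}, pairs of points lying in a common $\xi^x_t$ with $x\in A$ contribute at most $\varepsilon_K(R)|A|$, by \eqref{eq:pair}. Any other pair is reached by disjoint paths from distinct $x,y\in A$. These pairs contribute at most $\sum_{x\ne y}\tau_t*\tau_t*K(x-y)$, and each term is at most $C_K(1+t)^{1-d/\alpha}$.
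\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
(a) Fix $a$ with $q(a)>0$. Let $K':=K*q*(\delta_a+\delta_{-a})$, define $\En_R$ with $K'$, and choose $R$ with $\varepsilon_{K'}(R)\le\eta/4$. For $x\in B$, put $F:=B\setminus(x+\Lambda_R)$. Consider the event that $\xi^x_1=\{x+a\}$ and that $\xi^y_1=\emptyset$ for all other $y\in B\setminus F$. Its probability is at least some $c_R>0$, because $q<1$ is summable. It is independent of $\xi^F_1$, and
\[
\E\sum_{y\in\xi^F_1}K(x+a-y)\le\sum_{y\in F}K'(x-y).
\]
If the right side is at most $\eta/2$, Markov's inequality shows that $x+a\in\Iso_{K,\eta}(\xi^B_1)$ with probability at least $c_R/2$. Hence
\[
\E|\Iso_{K,\eta}(\xi^B_1)|\ge\tfrac12c_R\big(|B|-2\eta^{-1}\En_R(B)\big).
\]
Take $B=\xi^A_t$. Restarting at a fixed time $s$ and using \eqref{eq:energy}, we find $\limsup_t\E\En_R(\xi^A_t)\le\frac\eta4h_s(A)$. So the lower limit in (a) is at least $\frac14c_R\inf_sh_s(A)\ge\frac14c_RH(A)$.

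(b) We have $u\le Q_tu\le Ch_t$ for all $t$, and averaging gives $u\le CH$. Suppose that $\beta:=\sup_{A\ne\emptyset}u(A)/H(A)$ is positive. The function $f:=\beta H-u$ is nonnegative and satisfies $f\ge Q_tf$. With $K'':=K+\beta\bar\chi G$,
\[
\nabla_xf(A)\ge\beta-\sum_{y\in A}K''(x-y),\qquad x\notin A .
\]
Remove the points of $\Iso_{K'',\beta/2}(B)$ from $B$ and put them back one at a time. This shows that $f(B)\ge\frac\beta2|\Iso_{K'',\beta/2}(B)|$. By (a), $f\ge\liminf_tQ_tf\ge cH$ for some $c>0$. Thus $u\le(\beta-c)H$, which contradicts the definition of $\beta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
\emph{Convergence of $\chi_t$.} Let $\am:=\limsup_t\chi_t$ and $f_t:=\am H-h_t$. These functions are $K$-regular for $K:=2\bar\chi^2G$. The function $u:=\limsup_t(-f_t)$ satisfies $u\le Q_1u$, by the reverse Fatou lemma. It vanishes on singletons, so \eqref{eq:regular} gives the last hypothesis of Lemma~\ref{lem:max}(b). Hence $\liminf_tf_t(F)\ge0$ for every $F$.

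Suppose that $f_t(\{0\})\ge2\eta>0$ for infinitely many $t$. For such $t$, and $B':=B\setminus\Iso_{K,\eta}(B)$, we have $f_t(B)\ge f_t(B')+\eta|\Iso_{K,\eta}(B)|$. Cut $B'$ along a uniformly shifted grid of cubes of side $L$. Each piece is a translate of one of finitely many sets, so $f_t\ge-\varepsilon'_{L,t}$ on every piece, where $0\le\varepsilon'_{L,t}\to0$ as $t\to\infty$. Two points $x,y$ are separated with probability at most $1\wedge(d|x-y|/L)$. Averaging \eqref{eq:regular} over the shift gives
\[
f_t(B')\ge-\varepsilon'_{L,t}|B|-\sum_{x,y\in B}K(x-y)\big(1\wedge d|x-y|/L\big).
\]
Take $B=\xi_s$ and use \eqref{eq:pair}:
\[
\am-\chi_{t+s}=\E f_t(\xi_s)\ge\eta\,\E|\Iso_{K,\eta}(\xi_s)|-\bar\chi\varepsilon'_{L,t}-\bar\chi\sum_zG(z)K(z)\big(1\wedge d|z|/L\big).
\]
Choose $L$ large and then $t$ large. By Lemma~\ref{lem:max}(a), the right side has a positive lower limit as $s\to\infty$. This contradicts the definition of $\am$, so $\chi_t\to\am$.

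\emph{A renewal equation.} Let $J:=q\ind_{\Z^d\setminus\Lambda_\ell}$, and call a bond long if its length exceeds $\ell$. We claim that
\begin{equation}\label{eq:renewal}
\Big\|\tau_t-\tau^\ell_t-\sum_{s<t}\tau^\ell_s*J*\tau_{t-1-s}\Big\|_1\le C\|J\|_\infty t^3 .
\end{equation}
Let $I_s$ be the indicator that $(z,t)$ is reached from the origin when all long bonds starting before time $s$ are deleted. Then $\tau_t(z)-\tau^\ell_t(z)=\sum_{s<t}\E[I_s-I_{s+1}]$. Let $N_s$ count the open long bonds from $\xi^\ell_s\times\{s\}$ whose endpoint is connected to $(z,t)$. Then $\E N_s=\tau^\ell_s*J*\tau_{t-1-s}(z)$. The difference $N_s-(I_s-I_{s+1})$ is nonnegative. It is at most the number of counted bonds without which $\xi^\ell_s\times\{s\}$ is still connected to $(z,t)$. For such a bond, $E(x,y,z)$ occurs in the full model, and this event is independent of the bond. So \eqref{eq:renewal} follows from \eqref{eq:loss} and the bound $\E|\xi_s|^2\le\bar\chi^2(s+1)$.

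\emph{The stable limit.} Fix $k$ and $\delta\in(0,1)$. Put $\ell:=\delta n^{1/\alpha}$ and $k_n:=k/b(n)$, and let $a_t,a^\ell_t$ be the Fourier transforms of $\tau_t,\tau^\ell_t$ at $k_n$. Below, all errors are uniform in $t\le n$, the $O$-constants do not depend on $\delta$, and $o(1)$ refers to $n\to\infty$ with $\delta$ fixed. Let $\mu:=\mu_\ell$, $\nu:=\sum_xJ(x)(1-\cos k_n\cdot x)$ and $r:=\chi^\ell-a^\ell\ge0$. By \eqref{eq:kernel} and Lemma~\ref{lem:apriori},
\[
n\mu=O(\delta^{-\alpha}),\qquad n\nu=\frac{|k|^\alpha}\am+O(\delta^{2-\alpha})+o(1),\qquad \sum_tr_t=O(\delta^{2+\alpha}n),\qquad r_n=O(e^{-c/\delta^\alpha}).
\]
The error in \eqref{eq:renewal} is at most $C_\delta n^{2-d/\alpha}=o(1)$. Evaluate it at the frequencies $0$ and $k_n$, and note that $(\mu-\nu)\,r\star a=O(\delta^2)$. This gives
\[
\chi=\chi^\ell+\mu\,\chi^\ell\star\chi+o(1),
\qquad
a-\mu\,\chi^\ell\star a=\chi^\ell-\nu\,\chi^\ell\star a-r+O(\delta^2)+o(1).
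\]
Apply the map $f\mapsto f+\mu\,\chi\star f$ to the second equation. This map has norm $O(\delta^{-\alpha})$ on bounded sequences indexed by $t\le n$. By the first equation it sends $\chi^\ell$ to $\chi+o(1)$, and it sends $r$ to $r+O(\delta^2)$. We obtain $a=\chi-\nu\,\chi\star a-r+O(\delta^{2-\alpha})+o(1)$. Since $\chi_t\to\am$, this can be written as
\[
a_t=\am-\frac{|k|^\alpha}n\sum_{s<t}a_s+\epsilon_t,\qquad \epsilon_t=\chi_t-\am-r_t+O(\delta^{2-\alpha})+o(1).
\]
By Gronwall's lemma,
\[
\big|a_n-\am(1-|k|^\alpha/n)^n\big|\le|\epsilon_n|+\frac Cn\sum_{s<n}|\epsilon_s|=O(\delta^{2-\alpha})+o(1).
\]
Letting $n\to\infty$ and then $\delta\downarrow0$ proves \eqref{eq:clt}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mart}]
We have $|\nabla_xQ_mf|\le\bar\chi$ for all $m$. Given $\xi^A_r$, reveal the indicators of $\{y\in\xi^A_{r+1}\}$ one at a time, and let $p_y$ be their means. This writes $M_{r+1}-M_r$ as a sum of martingale increments, each a centred indicator times a predictable factor bounded by $\bar\chi$. For $|\lambda|\le1$, each increment has conditional moment generating function at most $e^{C\lambda^2p_y}$. Hence
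\[
\E\big[e^{\lambda(M_{r+1}-M_r)}\mid\xi^A_r\big]\le e^{C\lambda^2|\xi^A_r|},
\]
which gives the first claim. Taking $\lambda=\pm|\xi_r^A|^{-1/2}$ when $\xi^A_r\ne\emptyset$ gives $\E|M_{r+1}-M_r|^p\le C_p\E|\xi^A_r|^{p/2}$. The second claim follows from the inequalities of Burkholder and Minkowski. For $f(A)=|A|$ it yields $\E|\xi_t|^{2p}\le C_p(1+t^p\max_{r<t}\E|\xi_r|^p)$. The last claim follows by induction when $p$ is a power of $2$, and then by H\"older's inequality for all $p\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:restart}]
\emph{Locality.} Let $w$ depend only on $A\cap\Lambda_{R_0}$, and let $\|g\|_\infty\le1$. In $\nabla_x\nabla_yQ_tw[g]$, a site $z$ contributes only if both $\xi^x_t$ and $\xi^y_t$ meet $z+\Lambda_{R_0}$. By \eqref{eq:collision}, $Q_tw[g]$ is therefore $K$-regular, for a potential $K$ that depends only on $w$.

Next let $f$ be any $K$-regular function, and let $x\in A'\subset A$. By \eqref{eq:regular},
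\begin{equation}\label{eq:loc1}
|\nabla_xf(A_{<x})-\nabla_xf(A'_{<x})|\le\sum_{y\in A\setminus A'}K(x-y).
\end{equation}
Let $\tilde\xi$ be an independent copy of $\xi^x_1$. The martingale increment in the definition of $\Gamma_xf(A)$ equals
\[
\E\big[f(\xi^x_1\cup\xi_1^{A\setminus\{x\}})-f(\tilde\xi\cup\xi_1^{A\setminus\{x\}})\ \big|\ \xi^y_1,\,y\le x\big],
\]
and is bounded by $C(1+|\xi^x_1|)$. Replacing $A$ by $A'$ changes the integrand by at most
\[
\sum_{z'\in\xi_1^{A\setminus A'}}\Big(\sum_{z\in\xi^x_1}K(z-z')+\sum_{z\in\tilde\xi}K(z-z')\Big).
\]
The three random sets here are independent, and $\E[1+|\xi_1^x|;\,z\in\xi^x_1]\le Cq(z-x)$. Hence $\Gamma_xf\le C$ and
\begin{equation}\label{eq:loc2}
|\Gamma_xf(A)-\Gamma_xf(A')|\le C\sum_{y\in A\setminus A'}(q*K*q)(x-y).
\end{equation}
Taking $f=H$ shows that $w_1$ and $w_2$ are quasi-local.

\emph{Fixed initial sets.} We claim that for each local $w$ there is a constant $\langle w\rangle$ such that
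\begin{equation}\label{eq:fixed}
u(A):=\limsup_{t\to\infty}\ \sup_{g\in\mathcal L_t}\big|Q_tw[g](A)-\langle w\rangle H(A)\,\Pi_tg(0)\big|=0\qquad\text{for all }A .
\end{equation}
It suffices to prove this for $A=\{0\}$. Indeed, $u$ then vanishes on all singletons, because $\mathcal L_t$ is translation invariant and $|\Pi_tg(x)-\Pi_tg(0)|\le|x|/b(t)$. By \eqref{eq:regular}, $u$ then satisfies the first and last hypotheses of Lemma~\ref{lem:max}(b). Moreover $\mathcal L_t\subset\mathcal L_{t-1}$, and $\Pi_tg(0)-\Pi_{t-1}g(0)\to0$ uniformly over $\mathcal L_t$. So $u\le Q_1u$ by the reverse Fatou lemma, and Lemma~\ref{lem:max}(b) gives $u=0$.

For $w=w_0$, the case $A=\{0\}$ follows from \eqref{eq:clt}, with $\langle w_0\rangle=\am$, because weak convergence is uniform over bounded sets of Lipschitz functions. So \eqref{eq:fixed} holds for $w_0$. Now let $w(A)=\ind_{\{A\cap F\ne\emptyset\}}$ and $g^-(x):=g(-x)$. By time reversal,
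\[
Q_tw[g](\{0\})=\sum_xg(x)\Pro(-x\in\xi^F_t)=Q_tw_0[g^-](F).
\]
Since $\Pi_tg^-(0)=\Pi_tg(0)$, the case $A=\{0\}$ holds for this $w$, with $\langle w\rangle=\am H(F)$. By inclusion--exclusion, every local observable is a finite linear combination of these. This proves \eqref{eq:fixed}. Taking $g=1$ identifies $\langle w\rangle$ as the stated limit.

\emph{General initial sets.} Write $Q_tw[g](A)=\sum_{x\in A}\nabla_xQ_tw[g](A_{<x})$. In the term indexed by $x$, both here and in $w_1[\Pi_tg](A)$, replace $A$ by $A\cap(x+\Lambda_R)$. By \eqref{eq:loc1}, the total error is at most $\En_R(A)$ for a suitable potential. After translation by $-x$ only finitely many sets remain, so \eqref{eq:fixed} gives \eqref{eq:restart1}.

In the same way, \eqref{eq:loc2} reduces \eqref{eq:restart2} to showing, for fixed $F\ni0$, that
\[
\Gamma_0(Q_t\bar g)(F)-(\am\Pi_tg(0))^2\,\Gamma_0H(F)\longrightarrow0\qquad\text{uniformly in }g\in\mathcal L_t .
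\]
The map $f\mapsto\Gamma_0f(F)^{1/2}$ is a seminorm bounded by $(\E f(\xi^F_1)^2)^{1/2}$. For $f=Q_t\bar g-\am\Pi_tg(0)H$ this bound tends to $0$ uniformly in $g$, by \eqref{eq:fixed} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lln}]
A set of at most $N$ points dies in one step with probability at least $c^N$. Hence $\Pro(0<|\xi_t|\le N)\le c^{-N}(\theta_t-\theta_{t+1})\to0$. Since $\E|\xi_t|\le\bar\chi$, it follows that $\E|\xi_t|^{1/2}\to0$.

First let $w$ be local. Subtracting a multiple of $w_0$ and rescaling, we may assume that $\langle w\rangle=0$ and $\|g_n\|_\infty\le1$. Fix $R$ and $s$, so that $g_n\in\mathcal L_s$ for large $n$, and condition on $\xi_{t_n-s}$. We bound the conditional mean of $w[g_n](\xi_{t_n})$ by \eqref{eq:restart1} and \eqref{eq:energy}. By Lemma~\ref{lem:mart}, its conditional variance is at most $Cs|\xi_{t_n-s}|$. Thus
\[
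\E|w[g_n](\xi_{t_n})|\le\bar\chi\varepsilon_{R,s}+\varepsilon_K(R)+C\sqrt s\ \E|\xi_{t_n-s}|^{1/2}.
\]
Let $n$, then $s$, then $R$ tend to infinity.

If $w$ is quasi-local, then $w^R(A):=w(A\cap\Lambda_R)$ is local. By \eqref{eq:energy}, $\E|(w-w^R)[g](\xi_t)|\le\|g\|_\infty\varepsilon_K(R)$ for all $t$. So both the existence of $\langle w\rangle$ and the convergence pass from $w^R$ to $w$.

Finally, $\langle w_1\rangle=\lim_t\E H(\xi_t)=1$. The number $2\eta:=w_2(\{0\})=\Var H(\xi_1)$ is positive, because $H(\xi_1)$ has mean $1$ and vanishes with positive probability. By quasi-locality, $w_2[1](B)\ge\eta|\Iso_{K,\eta}(B)|$. So $\langle w_2\rangle>0$ by Lemma~\ref{lem:max}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:laplace}]
Write $U_n\approx U_n'$ if $n\E|U_n-U'_n|\to0$. By Lemma~\ref{lem:mart}, $n\E X^n_r(1)^p$ is bounded for $r\le t$ and each $p\ge1$. A fixed positive multiple of $\phi_n$ belongs to $\mathcal L_m$ for all $m\le nt$. Therefore \eqref{eq:restart1} for $w_0$, \eqref{eq:energy}, and Lemma~\ref{lem:lln} for $w_1$ give
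\begin{equation}\label{eq:mean}
m_n:=\E_sX^n_t(\phi)\approx x_n:=X^n_s(P_{t-s}\phi).
\end{equation}
The conditional variance of $X^n_t(\phi)$ is
\[
v_n=\frac1n\sum_{i=\lfloor ns\rfloor}^{\lfloor nt\rfloor-1}\E_s\Big[\frac1n\Gamma\big(Q_{\lfloor nt\rfloor-i-1}\bar\phi_n\big)(\xi_i)\Big].
\]
The variable in brackets is at most $C|\xi_i|/n$. For $i=\lfloor nr\rfloor$ with $r\in(s,t)$ fixed, it is $\approx\gamma X^n_r((P_{t-r}\phi)^2)$, by \eqref{eq:restart2}, \eqref{eq:energy} and Lemma~\ref{lem:lln} for $w_2$. Write the sum as an integral over $r$. Dominated convergence and \eqref{eq:mean} give
\[
v_n\approx y_n:=\gamma\int_s^tX^n_s\big(P_{r-s}\big((P_{t-r}\phi)^2\big)\big)\diff r .
\]

Put $\delta:=t-s$. The constants below depend only on upper bounds for $\|\phi\|_\infty$ and $t$. Taylor's formula and Lemma~\ref{lem:mart} with $p=3$ give
\[
n\,\E\big|\E_se^{-X^n_t(\phi)}-e^{-m_n}(1+v_n/2)\big|\le n\,\E|X^n_t(\phi)-m_n|^3\le C\delta^{3/2}+o(1).
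\]
Next, $e^{-m_n}(1+v_n/2)\approx e^{-x_n}(1+y_n/2)$, because
\[
n\E\big[(1\wedge|m_n-x_n|)y_n\big]\le(n\E|m_n-x_n|)^{1/2}(n\E y_n^2)^{1/2}\longrightarrow0 .
\]
By \eqref{eq:V}, $X^n_s(V_\delta\phi)=x_n-y_n/2+O(\delta^2X^n_s(1))$, and $y_n=O(\delta X^n_s(1))$. So $e^{-x_n}(1+y_n/2)$ differs from $e^{-X^n_s(V_\delta\phi)}$ by at most $C\delta^2(X^n_s(1)+X^n_s(1)^2)$. Altogether,
\[
\limsup_nn\,\E\big|\E_se^{-X^n_t(\phi)}-e^{-X^n_s(V_{t-s}\phi)}\big|\le C(t-s)^{3/2}.
\]
Now split $[s,t]$ into $N$ equal intervals $[s_i,s_{i+1}]$, and apply this bound on each of them to the function $V_{t-s_{i+1}}\phi$. By the tower property, the upper limit is at most $CN^{-1/2}$. Let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Since $d>2\alpha$, we can choose $\zeta\in(\alpha/(d-\alpha),1)$. Put $k:=\lceil n^\zeta\rceil$, so that $nk^{1-d/\alpha}\to0$, and let $\omega:=\sup_{r\le3\delta}\|P_r\phi-\phi\|_\infty$.

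Let $A$ be any set with $|A|\le Ln$, and let $2k\le t\le3\delta n$. Write $Q_t\bar\phi_n(A)=\E\,Q_{t-k}\bar\phi_n(\xi^A_k)$, and apply \eqref{eq:restart1} and \eqref{eq:energy}. As $w_1\ge0$ and $\E w_1[1](\xi^A_k)=H(A)\le|A|$, we get
\[
\big|Q_t\bar\phi_n(A)-\am\,\E w_1[\phi_n](\xi^A_k)\big|\le\am\omega|A|+C|A|\Big(\sup_{s\ge k}\varepsilon_{R,s}+\varepsilon_K(R)+|A|k^{1-d/\alpha}\Big).
\]
The subtracted term does not depend on $t$. Since $2\am L\omega<\eta/2$, we may take $R$ large and then $n$ large to obtain
\begin{equation}\label{eq:anystate}
|Q_{2k+m}\bar\phi_n(A)-Q_{2k}\bar\phi_n(A)|\le\eta n/2\qquad\text{for all }|A|\le Ln,\ 0\le m\le2\delta n .
\end{equation}

Now let $t\le Tn$, $m\le2\delta n$ and $t_0:=(t-2k)\vee0$. On $\{t\le\rho\}$ we have $\sum_{r=t_0}^{t-1}|\xi_r|\le2kLn$. Apply the exponential bound of Lemma~\ref{lem:mart}, with $\lambda$ a small multiple of $\pm1/k$. This gives
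\[
\Pro\big(t\le\rho,\ |Q_m\bar\phi_n(\xi_t)-Q_{m+t-t_0}\bar\phi_n(\xi_{t_0})|>\eta n/4\big)\le2e^{-cn/k}.
\]
There are $O(n^2)$ pairs $(t,m)$, so the union of these events has probability $o(1/n)$. Off this union, for $t\le\rho\wedge Tn$,
\[
|Q_m\bar\phi_n(\xi_t)-\bar\phi_n(\xi_t)|\le\eta n/2+|Q_{m+t-t_0}\bar\phi_n(\xi_{t_0})-Q_{t-t_0}\bar\phi_n(\xi_{t_0})| .
\]
If $t\ge2k$, the last term is at most $\eta n/2$ by \eqref{eq:anystate}. If $t<2k$, then $\xi_{t_0}=\{0\}$ and the last term is at most $2\bar\chi\|\phi\|_\infty$. In both cases $\xi_t\in\mathcal G_n$ for large $n$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:rpt}}

Let $\Psi(X):=\prod_j\int e^{ik_j\cdot x}X_{t_j}(\mathrm dx)$ and $s:=\min_jt_j$. The expression under the limit equals
\[
n\,\E\Psi(X^n)=n\theta_{\lfloor ns\rfloor}\,\E\big[\Psi(X^n)\mid X^n_s\ne0\big].
\]
The prefactor tends to $\am\Can(X_s\ne0)$. The map $\Psi$ is continuous at continuous paths. By Lemma~\ref{lem:mart} and H\"older's inequality, $n\E|\Psi(X^n)|^2$ is bounded, so $\Psi(X^n)$ is uniformly integrable under the conditional laws. The claim now follows from Theorem~\ref{thm:main}. \qed

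\section{Application to the incipient infinite cluster}

For spread-out short-range oriented percolation with $d>4$, van der Hofstad, den Hollander and Slade \cite{HHS} constructed the incipient infinite cluster by the lace expansion. In our setting it is the Doob transform by $H$. Since $Q_tH=H$, the formula
\[
\Pro_\infty(E):=\E[\ind_EH(\xi_t)],\qquad E\text{ determined by the bonds up to time }t,
\]
is consistent in $t$ and defines a probability measure.

\begin{theorem}[Incipient infinite cluster]
For every event $E$ as above,
\[
\Pro_\infty(E)=\lim_{n\to\infty}\frac{\E[\ind_E|\xi_n|]}{\chi_n}=\lim_{n\to\infty}\Pro(E\mid\xi_n\ne\emptyset).
\]
For every $T>0$, the law of $(X^n_t)_{t\le T}$ under $\Pro_\infty$ converges weakly to the law of $(X_t)_{t\le T}$ under the probability measure $X_T(1)\diff\Can$.
\end{theorem}

\begin{proof}
By the Markov property and dominated convergence, the first statement follows once we show that $h_n(A)/\chi_n$ and $\Pro(\xi^A_n\ne\emptyset)/\theta_n$ both tend to $H(A)$. The first limit is \eqref{eq:fixed} with $w=w_0$ and $g=1$. For the second, put
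\[
u(A):=\limsup_n\big|\Pro(\xi^A_n\ne\emptyset)/\theta_n-H(A)\big| .
\]
Then $u(A)\le2|A|$, and $u\le Q_1u$ because $\theta_{n-1}/\theta_n\to1$. Arguing as for \eqref{eq:collision}, we find
\[
\Pro(\xi^x_n\ne\emptyset,\ \xi^y_n\ne\emptyset)\le\theta_n^2+\sum_{s\le n}\tau_s*\tau_s(x-y)\,\theta_{n-s}\le\theta_n^2+\theta_{\lfloor n/2\rfloor}G(x-y)+Cn^{1-d/\alpha}.
\]
Divided by $\theta_n$, the right side tends to $2G(x-y)$. By inclusion--exclusion and the regularity of $H$, we get $\nabla_xu(A)\le(2+\bar\chi)\sum_{y\in A}G(x-y)$ for $x\notin A$. Lemma~\ref{lem:max}(b) gives $u=0$.

Up to time $\lfloor nT\rfloor$, the density of $\Pro_\infty$ with respect to $\Pro$ is $H(\xi_{\lfloor nT\rfloor})$. By Lemma~\ref{lem:lln} for $w_1$, it differs from $(n/\am)X^n_T(1)$ by $o(1)$ in $L^1(\Pro)$. The last statement therefore follows from Theorem~\ref{thm:main} with $s=T$, using uniform integrability as in the proof of Corollary~\ref{cor:rpt}.
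\end{proof}

\end{document}
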